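\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{standing}{Standing hypotheses}
\numberwithin{equation}{section}

\def\s{{\rm s}}\def\u{{\rm u}}\def\cu{{\rm cu}}\def\cc{{\rm c}}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bN{\mathbb N}\def\bT{\mathbb T}
\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cW{\mathcal W}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\dimH{\dim_{\rm H}}\def\dimB{\dim_{\rm B}}
\DeclareMathOperator{\dist}{dist}

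\begin{document}

\title[Hausdorff dimension of hyperbolic graphs]{Hyperbolic graphs:\\ Hausdorff dimension without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff dimension of invariant graphs of partially hyperbolic skew products over surface diffeomorphisms. For a smooth skew product over an Anosov map, either the graph is Lipschitz or its Hausdorff and box dimensions both equal the value given by a pressure equation. No pinching, genericity, or linearity is assumed. Some smoothness is necessary: over the cat map we find the exact H\"older threshold below which this dichotomy fails. Over an arbitrary basic set, the dimension formula holds for an open and dense set of smooth skew products, with no blender hypothesis. The main tool is an expansion of the stable holonomy modulo polynomials.
\end{abstract}

\maketitle

\section{Introduction}

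We determine the Hausdorff dimension of fractal graphs that occur as saddle sets of skew products in dimension three.

These sets are of interest for two reasons. They are two-variable relatives of the graphs of Weierstrass functions, and they are among the simplest nonconformal hyperbolic sets. Two obstacles separate them from basic sets of surface diffeomorphisms:
\begin{itemize}
\item projections along strong unstable leaves have overlaps, which can push the Hausdorff dimension below the box dimension;
\item the stable holonomy is in general only H\"older continuous, so the set cannot be treated as a product of its slices.
\end{itemize}
D\'iaz, Gelfert, Gr\"oger, and J\"ager \cite{DGGJ} computed the box dimension under a pinching condition which removes the second obstacle, and named the Hausdorff dimension as a further goal. We deal with both obstacles.

\subsection{Previous results on fractal graphs and repellers}

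Kaplan, Mallet-Paret, and Yorke \cite{KMY} found the box dimension of invariant tori of affine skew products over the cat map. Bedford \cite{Bed} obtained a pressure formula over expanding maps, and \cite{HNW} studies the regularity of graphs over hyperbolic maps. The formula of \cite{DGGJ} applies to $C^2$ pinched skew products over Anosov maps and one-dimensional attractors. It applies over Cantor sets when the graph is a fibered blender with the germ property.

For Weierstrass-type functions $\sum\lambda^{-n}\phi(b^nx)$ with integer $b$, the Hausdorff dimension was found in \cite{BBR,She} for $\phi(x)=\cos2\pi x$, and by Ren and Shen \cite{RS} for analytic $\phi$. Liu \cite{Liu} treats analytic $\phi$ and real $b$. The closest work to ours is that of Li, Pan, Tong, and Xu \cite{LPTX}, which builds on a projection theorem of Wu \cite{Wu}. They prove the expected dimension formula for $C^{1+\alpha}$ surface repellers with a dominated splitting whose strong unstable direction depends on the past \cite[Theorem B]{LPTX}, and for generic surface repellers. They also extend the Ren--Shen dichotomy to $\phi\in C^{1+\alpha}$, for every $\alpha>0$ \cite[Theorem F]{LPTX}.

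\subsection{Setting}

Let $\tau$ be a $C^{1+\alpha}$ diffeomorphism of a surface $M$. Let $\Xi$ be an infinite basic set of $\tau$ (compact, locally maximal, mixing, and hyperbolic), with splitting $F^\s\oplus F^\u$. Let
\[
T(\xi,x)=(\tau(\xi),T_\xi(x))
\]
be a $C^{1+\alpha}$ diffeomorphism of $M\times\bR$ with $\inf_{\Xi\times\bR}|T_\xi'(x)|>1$. There is a unique continuous $\Phi\colon\Xi\to\bR$ with $T_\xi(\Phi(\xi))=\Phi(\tau\xi)$, and we identify it with its graph. Put
\[
\mu(\xi)=\|d\tau|_{F^\s_\xi}\|,\qquad \lambda(\xi)=T_\xi'(\Phi(\xi)),\qquad \kappa(\xi)=\|d\tau|_{F^\u_\xi}\|.
\]

\begin{standing}
At every point of $\Xi$ we have $\mu<1<|\lambda|<\kappa$.
\end{standing}

This is the pointwise form of the Standing hypotheses of \cite{DGGJ}. Their Pinching hypothesis, $\max\kappa\cdot\max\mu\le\min|\lambda|$, is never assumed here. With $\varphi^\s=\log\mu$, $\varphi^\cu=-\log|\lambda|$, $\varphi^\u=-\log\kappa$, and $P$ the topological pressure for $\tau|_\Xi$, define $d^\s,d_1,d_2,d$ by
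\[
P(d^\s\varphi^\s)=P(d_1\varphi^\cu)=P\big(\varphi^\cu+(d_2-1)\varphi^\u\big)=0,\qquad d=\min\{d_1,d_2\}.
\]
Since $\varphi^\cu>\varphi^\u$, we have $d=d_2\ge1$ if $P(\varphi^\cu)\ge0$, and $d=d_1<1$ otherwise. For Anosov maps and one-dimensional attractors $P(\varphi^\u)=0$, so $d=d_2$ is the number used in \cite{DGGJ}.

\subsection{Anosov maps in the base}

Our main result is the following.

\begin{maintheorem}\label{tA}
Let $T$ be a $C^\infty$ skew product satisfying the Standing hypotheses, with $\Xi=M$ and $\tau$ Anosov. Then
\begin{itemize}
\item either $\Phi$ is Lipschitz, and has dimension two,
\item or $\dimH\Phi=\dimB\Phi=1+d$, where $P(\varphi^\cu+(d-1)\varphi^\u)=0$.
\end{itemize}
\end{maintheorem}

One would like to have this for all $C^{1+\alpha}$ maps, as for Weierstrass functions. That is false, already in the family of \cite{KMY}.

\begin{maintheorem}\label{tB}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $\bT^2$, with largest eigenvalue $\kappa$. Fix $\lambda\in(1,\kappa)$ and $\alpha\in(0,1)$, put $\gamma=\log\lambda/\log\kappa$, and consider $T(\xi,x)=(A\xi,\lambda x-p(\xi))$.
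\begin{itemize}
\item[(i)] If $\alpha>1-\gamma$, then for every $p\in C^{1+\alpha}$ either $\Phi$ is Lipschitz or $\dimH\Phi=\dimB\Phi=3-\gamma$.
\item[(ii)] If $\alpha<1-\gamma$, then there is $p\in C^{1+\alpha}$ such that $\Phi$ is not Lipschitz and $\dimH\Phi<\dimB\Phi=3-\gamma$.
\end{itemize}
\end{maintheorem}

\subsection{One-dimensional attractors and Cantor sets in the base}

Over Cantor sets the two dimensions can differ even for affine maps \cite{PU}, so some maps must be excluded. The next result needs no blender and also covers the regime $d=d_1<1$.

\begin{maintheorem}\label{tC}
Fix a $C^\infty$ diffeomorphism $\tau$ and an infinite basic set $\Xi$. Consider the $C^\infty$ skew products over $\tau$ which satisfy the Standing hypotheses, with the topology of $C^\infty$ convergence on compact sets. On an open and dense subset of this space, $\dimH\Phi=\dimB\Phi=d^\s+d$.
\end{maintheorem}

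For the box dimension alone, the pinching and $C^2$ assumptions in \cite[Theorems A and B]{DGGJ} can simply be dropped.

\begin{maintheorem}\label{tD}
Let $T$ be a $C^{1+\alpha}$ skew product satisfying the Standing hypotheses. Then $\overline{\dim}_{\rm B}\Phi\le d^\s+d$. If $\Xi$ is the whole surface or a one-dimensional attractor, and $\Phi$ is not Lipschitz, then $\dimB\Phi=d^\s+d$.
\end{maintheorem}

\begin{remark}[Relation to surface repellers]
When the stable holonomy is $C^{1+\theta}$, collapsing stable leaves produces a planar expanding system. If its strong direction depends on the past, one is essentially in the setting of \cite{LPTX}. Proposition~\ref{p.trans} below is our counterpart of that case, and Theorem~\ref{tB}(i) is the expected analogue of their Theorem F. In Theorem~\ref{tA} neither a differentiable quotient nor a nonintegrability condition is given.
\end{remark}

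\begin{remark}[What is left open]
We do not know whether Theorem~\ref{tA} holds for all $C^2$ skew products, even pinched ones. We also do not decide the endpoint $\alpha=1-\gamma$ in Theorem~\ref{tB}.
\end{remark}

\subsection{Main ingredients and organization}

Section~\ref{s.prelim} collects standard facts, and Section~\ref{s.example} constructs the example for Theorem~\ref{tB}(ii). In Section~\ref{s.lin} we linearize $T$ on unstable leaves. The projections of $\Phi$ along strong unstable leaves then form an affine iterated function system whose maps depend on the past.

In Section~\ref{s.entropy} we show that these projections have the expected entropy if cylinders are exponentially separated with high probability. The proof follows the scheme of Hochman \cite{Hoc}, developed further in \cite{BHR,HR,Rap}, but needs no finite-dimensional family of maps. Section~\ref{s.slices} converts this into a bound for every unstable slice, using superadditivity as in \cite{HS,PS}.

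Section~\ref{s.slope} proves separation. We split the slope of the stable bundle into a smooth part and a remainder $V$, and distinguish two cases:
\begin{itemize}
\item $V$ is not a polynomial. Then varying the \emph{future} of a point separates cylinders, however irregular the holonomy is.
\item $V$ is a polynomial. Then the holonomy is $C^1$, and either varying the \emph{past} separates cylinders or the topology of the torus forces $\Phi$ to be Lipschitz.
\end{itemize}
This alternative is modelled on the templates of Tsujii and Zhang \cite{TZ}; see also \cite{EPZ}. A related differentiation along a contracting direction appears in \cite[Section 6]{Liu}. The theorems are deduced in Section~\ref{s.proofs}.

\section{Preliminaries on hyperbolic sets and entropy}\label{s.prelim}

Logarithms are to base $2$. The letters $C,c,\theta$ denote positive constants which may change from line to line. We write $\lambda_n(\xi)=\lambda(\xi)\cdots\lambda(\tau^{n-1}\xi)$, and likewise $\kappa_n,\mu_n$.

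\subsection{Hyperbolic sets}

We use Markov partitions, bounded distortion, and Gibbs measures as in \cite{Bow}, together with the following facts.
\begin{itemize}
\item $\Phi$ is H\"older continuous. Over a local stable manifold of $\tau$ it lies in a local stable manifold of $T$, so it is uniformly Lipschitz there \cite{HNW,DGGJ}.
\item The stable and unstable holonomies of $\tau$ are uniformly $C^{1+\theta}$ \cite{PR}. If $\tau$ is smooth and Anosov, then $F^\s$ and $F^\u$ are $C^{1+\theta}$ \cite{Has}.
\item Local stable slices of $\Xi$ have Hausdorff and box dimension $d^\s$ \cite{MM,PV}.
\item An Anosov diffeomorphism of a closed surface is topologically conjugate to a linear automorphism of $\bT^2$ \cite{Fra,New}.
\item If a compact set $E$ has a Lipschitz map onto $J$ whose fibers all have Hausdorff dimension at least $t$, then $\dimH E\ge\dimH J+t$ \cite[2.10.25]{Fed}.
\end{itemize}

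\subsection{Entropy}

Let $\cD_k$ be the partition of $\bR$ into dyadic intervals of length $2^{-k}$. For a compactly supported probability $\nu$, let $H_k(\nu)$ be its entropy with respect to $\cD_k$, and put $H_{k,l}=H_{k+l}-H_k\in[0,l]$. Both $H_k$ and $H_{k,l}$ are concave. For a mixture of $N$ measures, $H_k$ exceeds the average of their entropies by at most $\log N$. Moreover, $H_k$ changes by $O(1)$ when the underlying random variable is translated, multiplied by a factor bounded away from $0$ and $\infty$, or perturbed by $O(2^{-k})$.

We need Hochman's inverse theorem, with its conclusion averaged over components.

\begin{theorem}[{\cite[Theorem 2.7]{Hoc}}]\label{t.hoch}
For $\varepsilon>0$ and an integer $p\ge1/\varepsilon$ there is $\delta>0$ such that the following holds for large $l$. If $\nu,\omega$ are probabilities on $[0,1]$ and $H_l(\omega*\nu)<H_l(\nu)+\delta l$, then there are disjoint $\cI,\cJ\subset\{1,\dots,l\}$ with $|\cI\cup\cJ|>(1-\varepsilon)l$ such that
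\[
H_{k,p}(\nu)\ge(1-3\varepsilon)p\quad(k\in\cI),\qquad H_{k,p}(\omega)\le3\varepsilon p\quad(k\in\cJ).
\]
\end{theorem}

\section{An example of dimension drop}\label{s.example}

We use the notation of Theorem~\ref{tB}, and eigencoordinates $(s,u)$ in which $A(s,u)=(s/\kappa,\kappa u)$. The invariant graph is $\Phi_p=\sum_{n\ge0}\lambda^{-n-1}p\circ A^n$. It is $\gamma$-H\"older if $p$ is Lipschitz.

\begin{proposition}\label{p.example}
If $\alpha<1-\gamma$, there is $p\in C^{1+\alpha}(\bT^2)$ such that $\Phi_p$ is not Lipschitz and $\dimH\Phi_p<3-\gamma$.
\end{proposition}

We start from a H\"older function $q$ which is locally constant almost everywhere. We then move its oscillations along orbits until they become isotropic, which gains smoothness.

\subsection{Construction}

Fix $\beta<1$ with $2\beta>1+\alpha+\gamma$, and $\beta'\in(\gamma,\beta)$. Code $A$ by a Markov partition, and choose a proper mixing subshift of finite type $\Sigma_0$ with entropy at least $\beta\log\kappa$. After refining the partition, some symbol does not occur in $\Sigma_0$; call it the \emph{marker}. There are $\asymp\kappa^n$ admissible words of length $n$, and at most $C\kappa_0^n$ of them are marker-free, where $\kappa_0<\kappa$.

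Let $K$ be large and let $w=w_{-K}\dots w_K$ be a nonconstant word of $\Sigma_0$. It defines a small rectangle in $\bT^2$. The measure of maximal entropy of $\Sigma_0$ induces probabilities on the stable and unstable sides of this rectangle. Their distribution functions $F(s),G(u)$ are $\beta$-H\"older, and are constant on every cylinder interval whose word contains a marker. Put
\[
f=F(1-F),\qquad g=G(1-G),\qquad q(s,u)=f(s)g(u),
\]
with $q=0$ outside the rectangle.

By mollification, write $f=\sum_{l\ge0}f_l$ with smooth $f_l$ supported in a fixed small interval and $\|f_l^{(i)}\|_\infty\le C\kappa^{(i-\beta)l}$ for $i\le2$. Decompose $g=\sum g_k$ in the same way. With $q_{lk}=f_l(s)g_k(u)$ and $t=t(l,k)=\lfloor(k-l)/2\rfloor$, define
\[
p=\sum_{l,k\ge0}\lambda^{t}\,q_{lk}\circ A^{-t}.
\]
The $(l,k)$ term has size $O(\lambda^t\kappa^{-\beta(k+l)})$, and each derivative costs a factor $O(\kappa^{(k+l)/2})$. Its $C^{1+\alpha}$ norm is therefore $O(\kappa^{(k+l)(\gamma+1+\alpha-2\beta)/2})$. Hence $p\in C^{1+\alpha}$.

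The difference $\Psi=\Phi_p-\Phi_q$ is the sum of the terms $\pm\lambda^{-n-1}q_{lk}\circ A^n$, where $-t\le n<0$ or $0\le n<-t$. The $C^{\beta'}$ norm of such a term is at most
\[
C\lambda^{-n}\kappa^{-\beta(k+l)}\max\{\kappa^{l-n},\kappa^{k+n}\}^{\beta'}\le C\kappa^{-(\beta-\beta')(k+l)},
\]
because $\lambda<\kappa^{\beta'}$. Hence $\Psi$ is $\beta'$-H\"older.

\subsection{Proof of Proposition~\ref{p.example}}

Suppose that $\Phi_p$ is Lipschitz. Then $\Phi_q$ is $\beta'$-H\"older. We have $q=\lambda\Phi_q-\Phi_q\circ A$ and $q(0)=0$. So for every point $\xi$ homoclinic to $0$, the series $\sum_{n\in\bZ}\lambda^{-n-1}q(A^n\xi)$ telescopes, and its sum is $0$ because $\lambda<\kappa^{\beta'}$. This is impossible, since $q\ge0$, $q\not\equiv0$, and homoclinic points are dense.

For the dimension we use a cover at two scales, as for self-affine carpets \cite{McM}. Fix a small $\varepsilon\in(0,1/4)$ and let $n$ be large. For a sequence $x$, let $W(x)$ be the union of the maximal marker-free subintervals of $[n,2n]$ of length at least $K$. Call $x$ \emph{good} if $|W(x)|\le\varepsilon n$, and \emph{bad} otherwise.

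Let $x,x'$ be good. Suppose that they agree on $[-n,n+K]$, that $W(x)=W(x')$, and that they agree on this set. Identifying sequences with points, we claim that
\[
|q(A^kx)-q(A^kx')|\le C\kappa^{-\beta(n+k)}\qquad(0\le k\le3n/2).
\]
We may assume $q(A^kx)\ne0$. The maximal marker-free interval $B\ni k$ of $x$ then contains $[k-K,k+K]$. Either $B$ ends before $n+K$, or $B\cap[n,2n]$ is a component of $W(x)$ which ends before $2n$. In both cases $x$ and $x'$ agree on the part to the right of $-n$ of $B$ and its bounding markers. So the $g$-factors are equal. The $f$-factors are equal too, unless $B$ reaches $-n$, in which case they differ by $O(\kappa^{-\beta(n+k)})$. This proves the claim.

Fix a cylinder on $[-n,n]$; its diameter is $O(\kappa^{-n})$. There are at most $C_K2^{\varepsilon'n}$ choices for the remaining data above, where $\varepsilon'\to0$ as $\varepsilon\to0$, independently of $K$. Hence the values of $\Phi_p=\Phi_q+\Psi$ at good points of the cylinder lie in $C_K2^{\varepsilon'n}$ intervals of length $O(\lambda^{-3n/2}+\kappa^{-\beta'n})$. Fix $\varepsilon$ small enough. Then the graph over all good points is covered by $\kappa^{(3-\gamma-c)n}$ cubes of side $\kappa^{-n}$.

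Next, $W(x)$ is a union of at most $(n+1)/K$ intervals. So it has at most $2^{\varepsilon''n}$ possible values, where $\varepsilon''\to0$ as $K\to\infty$. Each value with $|W|>\varepsilon n$ arises from at most $C^{n/K+1}\kappa^n(\kappa_0/\kappa)^{\varepsilon n}$ words on $[n,2n]$. Fix $K$ large enough. Then the bad points lie in $\kappa^{(4-c)n}$ cylinders on $[-2n,2n]$. Over each of these, $C\kappa^{2(1-\gamma)n}$ cubes of side $\kappa^{-2n}$ cover the graph.

For a small $c'>0$, the sum of the $(3-\gamma-c')$th powers of the sides of all these cubes tends to $0$ as $n\to\infty$. Thus $\dimH\Phi_p\le3-\gamma-c'$. \qed

\section{Linearizing coordinates and Markov structures}\label{s.lin}

In Sections~\ref{s.lin}--\ref{s.slices}, $T$ is only $C^{1+\alpha}$. Some constructions depend on a choice of unit vectors in $F^\s_\xi$ and $F^\u_\xi$. We regard this choice as part of $\xi$, and suppress the resulting signs of $\mu$ and $\kappa$.

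\subsection{Coordinates on unstable leaves}

Let $\phi_\xi$ be the standard linearizing parametrization of the unstable manifold of $\xi$. Thus $\phi_\xi(0)=\xi$, $|\phi_\xi'(0)|=1$, and $\tau\phi_\xi(u)=\phi_{\tau\xi}(\kappa(\xi)u)$. It is as smooth as $\tau$, with uniform bounds. Write $T^{-n}(\eta,x)=(\tau^{-n}\eta,T_\eta^{-n}(x))$.

\begin{lemma}\label{l.L}
There is $r>0$ such that the limit
\[
L_\xi(\eta,x)=\lim_{n\to\infty}\lambda_n(\tau^{-n}\xi)\big(T^{-n}_\eta(x)-\Phi(\tau^{-n}\xi)\big)
\]
exists for $\eta=\phi_\xi(u)$, $|u|\le r$, $|x-\Phi(\xi)|\le r$. It has the following properties.
\begin{itemize}
\item[(a)] $L_\xi$ is $C^1$ with uniform bounds, $\frac12\le\partial_xL_\xi\le2$, and $\xi\mapsto L_\xi$ is H\"older in the uniform norm. If $T$ is smooth, the bounds and the H\"older dependence hold in every $C^k$ norm.
\item[(b)] $L_\xi(\xi,\Phi(\xi))=0$ and $L_{\tau\xi}\circ T=\lambda(\xi)L_\xi$.
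\item[(c)] If $\eta\in\Xi$ is close to $\xi$ on its unstable manifold, then $L_\xi=L_\xi(\eta,\Phi(\eta))+\ell(\xi,\eta)L_\eta$. Here $\ell(\xi,\eta)=\lim\lambda_n(\tau^{-n}\xi)/\lambda_n(\tau^{-n}\eta)$ is H\"older and bounded away from $0$ and $\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Center the fiber coordinate $y$ at the graph point over $\tau^{-n}\xi$, and let $g_n(u,y)$ be the fiber component of $T^{-1}$ there. Evaluate $\lambda_n,\kappa_n$ at $\tau^{-n}\xi$. The $n$th approximation $y_n$ to $L_\xi$ satisfies
\[
y_{n+1}=y_n+E_n(u,y_n),\qquad E_n(u,y)=\lambda_{n+1}g_n(u/\kappa_n,y/\lambda_n)-y.
\]
We have $E_n(0,0)=0$, $\partial_uE_n=O(|\lambda_n|/\kappa_n)$, and $\partial_yE_n=O(|\lambda_n|^{-\alpha}(|u|+|y|)^\alpha)$. In the smooth case $\partial_u^a\partial_y^bE_n=O(|\lambda_n|^{1-b}\kappa_n^{-a})$ for $a+b\ge2$. All these bounds are exponentially small in $n$. So for small $r$ the $y_n$ converge exponentially fast in $C^1$, respectively $C^k$, and $\partial_xL_\xi$ is close to $1$.

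The function $y_n$ is H\"older in $\xi$ with constant at most $C^n$. Together with exponential convergence, this makes the limit H\"older in $\xi$. Interpolation gives the same in $C^k$. Items (b) and (c) follow from the definition.
\end{proof}

The level curves of $L_\xi$ are the strong unstable leaves. In the coordinates $u$ and $z=L_\xi$, the map $T$ is linear:
\begin{equation}\label{e.diag}
T(u,z)=(\kappa(\xi)u,\lambda(\xi)z).
\end{equation}
Fix a small window $\cW_\xi=\{|u|,|z|\le r_0\}$. Let $\Gamma_\xi$ be the part of $\Phi$ over $\phi_\xi([-r_1,r_1])$, with $r_1$ so small that $\Gamma_\xi\subset\frac14\cW_\xi$. Then $T^{-1}\cW_{\tau\xi}\subset\cW_\xi$ and $T^{-1}\Gamma_{\tau\xi}\subset\Gamma_\xi$.

For nearby points of $\Xi$ on one unstable manifold put $D(\xi,\eta)=L_\xi(\eta,\Phi(\eta))$. Then
\begin{equation}\label{e.D}
D(\tau\xi,\tau\eta)=\lambda(\xi)D(\xi,\eta),\qquad D(\xi,\zeta)=D(\xi,\eta)+\ell(\xi,\eta)D(\eta,\zeta).
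\end{equation}
Also, $|D(\xi,\eta)|$ and $|\Phi(\eta)-\Phi(\xi)|$ are comparable up to an additive error $O(\dist(\xi,\eta))$.

\subsection{Markov rectangles}

Fix a Markov partition of sufficiently small diameter, and one of its rectangles $\cR$. The local product structure gives bi-Lipschitz coordinates $\cR=J\times U$, where $\{j\}\times U$ are the unstable fibers. An admissible word $v$ of length $n$ starting at $\cR$ defines a cylinder $U_v\subset U$. Let $\lambda_v,\kappa_v$ be the values of $\lambda_n,\kappa_n$ at some point of $J\times U_v$. Then $U_v$ has diameter $\asymp\kappa_v^{-1}$. By \eqref{e.D},
\begin{equation}\label{e.osc}
\operatorname{osc}\big(\Phi,\{j\}\times U_v\big)\le C|\lambda_v|^{-1}.
\end{equation}

The first claim of the next lemma is essentially the height estimate of \cite[Section 5]{DGGJ}.

\begin{lemma}\label{l.osc}
Let $\Xi$ be the whole surface or a one-dimensional attractor, and assume that $\Phi$ is not Lipschitz. Then the oscillation in \eqref{e.osc} is at least $c|\lambda_v|^{-1}$ for all long words $v$. No nonzero polynomial in $(u,z)$ vanishes on $\Gamma_\xi$. There are arbitrarily close points $\eta\ne\eta'$ with $D(\eta,\eta')=0$.
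\end{lemma}

\begin{proof}
Suppose that $D$ vanishes on an unstable arc. It then vanishes locally along the forward images of the arc, which become dense, so $D\equiv0$. Then $\Phi$ is Lipschitz along unstable manifolds as well as along stable ones, hence Lipschitz. This is excluded. By compactness, $\max|D|\ge c$ on every unstable fiber of every rectangle. Pulling back by \eqref{e.D} gives $\max|D|\ge c|\lambda_v|^{-1}$ on $\{j\}\times U_v$. The first claim follows because $|\lambda_v|/\kappa_v\to0$.

The cylinders are intervals, so $\sum\kappa_v^{-1}\asymp1$ over the subcylinders of a given cylinder with a given length. The corresponding sums of $|\lambda_v|^{-1}$ tend to infinity. Hence $D(\xi,\cdot)$ has unbounded variation on every arc. In particular it is not analytic in $u$ on any arc, and not injective on any arc. This gives the other two claims.
\end{proof}

\begin{lemma}\label{l.torus}
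Let $\tau$ be Anosov. Suppose that $D(\xi,\eta)=0$ implies $D(\xi',\eta')=0$ whenever the four points are sufficiently close and $\xi',\eta'$ are the images of $\xi,\eta$ under a local stable holonomy. Then $\Phi$ is Lipschitz.
\end{lemma}

\begin{proof}
Assume not, and use coordinates on $\bT^2$ in which $\tau$ is a linear map $A$. Stable holonomies are then translations. By Lemma~\ref{l.osc}, $D(\xi,\xi+v)=0$ for some $\xi$ and some very short unstable vector $v\ne0$. Move $\xi$ in small steps along its stable line, which is dense. By continuity, $D(\xi,\xi+v)=0$ for all $\xi$. By \eqref{e.D} the same holds for all short vectors $kA^{-n}v$, with $k\in\bZ$ and $n\ge0$. These are dense among short unstable vectors, so $D\equiv0$, a contradiction.
\end{proof}

\subsection{Horseshoes}

A \emph{loop} of length $N$ is an admissible word $a$ describing a return from $\cR$ to $\cR$ in $N$ steps. It defines maps $j\mapsto ja$ of $J$ and $u\mapsto au$ of $U$ by $\tau^N(j,au)=(ja,u)$. Fix $u_*\in U$ and put
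\[
Z_j(u)=D\big((j,u_*),(j,u)\big).
\]
By \eqref{e.D},
\begin{equation}\label{e.ifs}
Z_j(au)=t(j,a)+\rho(j,a)Z_{ja}(u),
\end{equation}
where $t(j,a)=Z_j(au_*)$ and $\rho(j,a)=\ell((j,u_*),(j,au_*))/\lambda_N(j,au_*)$. The functions $Z_j$ are uniformly bounded. Both $Z_j$ and $\rho(j,a)$ are H\"older in $j$, and the sign of $\rho(j,a)$ does not depend on $j$. For a word $w$ of loops we define $t(j,w)$ and $\rho(j,w)$ by iterating \eqref{e.ifs}.

For a set $\cA$ of loops of a common length $N$, put
\[
h=\log|\cA|,\qquad \chi^\cc=\max_{j,a}\big(-\log|\rho(j,a)|\big),\qquad \chi^\u=\max_{j,a,u}\log\kappa_N(j,au),
\]
\[
d(\cA)=\min\Big\{\frac h{\chi^\cc},\ 1+\frac{h-\chi^\cc}{\chi^\u}\Big\}.
\]

\begin{lemma}\label{l.horse}
Let $J_1,J_2\subset J$ and $U_1,\dots,U_p\subset U$ be nonempty open sets with closures in the interiors of $J$ and $U$. For every $\varepsilon>0$ there is $\cA$ such that:
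\begin{itemize}
\item[(a)] each $Ja$ lies in some $J_l$, and each $aU$ in some $U_l$; every $J_l$ contains some $Ja$, and every $U_l$ some $aU$;
\item[(b)] $|\cA|\ge2$, $|\rho(j,a)|\le1/2$, $\chi^\cc<\chi^\u$, and $d(\cA)>d-\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the equilibrium state of the potential which defines $d$. Its entropy $h_0$ and its exponents $\chi_0^\cc<\chi_0^\u$ satisfy $\min\{h_0/\chi_0^\cc,1+(h_0-\chi_0^\cc)/\chi_0^\u\}=d$. By the Shannon--McMillan--Breiman and Birkhoff theorems, there are $2^{(h_0-o(1))n}$ words of length $n$ along which the averages of $\log|\lambda|$ and $\log\kappa$ are $\chi_0^\cc+o(1)$ and $\chi_0^\u+o(1)$. By mixing, we can extend them to loops of a common length $n+O(1)$, using prefixes and suffixes which ensure (a). For large $n$ we get (b).
\end{proof}

From now on $\cA$ is always as in this lemma, and constants may depend on it. We call its elements letters, and identify $i\in\cA^\bN$ with a point of $U$. Distinct letters have cylinders with disjoint interiors. So (a) and bounded distortion give
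\begin{equation}\label{e.gap}
\dist(wi,w'i')\ge c2^{-n\chi^\u},\qquad \dist(jw,jw')\ge c^n
\end{equation}
for distinct $w,w'\in\cA^n$, all $i,i'\in\cA^\bN$, and all $j\in J_1\cup J_2$.

\section{Entropy of projections along strong unstable leaves}\label{s.entropy}

Random letters are independent and uniform in $\cA$. Let $\nu_j$ be the law of $Z_j(i)$. The \emph{$k$-prefix} of $i$, relative to $j$, is the shortest prefix $w$ with $|\rho(j,w)|\le2^{-k}$. Then $|\rho(j,w)|\asymp2^{-k}$. Given $w$, the variable $Z_j(i)$ has law $t(j,w)+\rho(j,w)\nu_{jw}$. Concavity gives
\begin{equation}\label{e.super}
H_{k,l}(\nu_j)\ge\bE_wH_l(\nu_{jw})-C.
\end{equation}
Hence $\underline H_l=\inf_{j\in J}H_l(\nu_j)$ satisfies $\underline H_{k+l}\ge\underline H_k+\underline H_l-C$. So the limit
\[
\Delta=\lim_{l\to\infty}\underline H_l/l\in[0,1]
\]
exists.

\begin{definition}\label{d.sep}
We call $\cA$ \emph{separated} if there are $K,K'\in\bN$ such that, for all large $n$, all $j\in J$, and all distinct $I,I'\in\cA^n$,
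\[
\bP\big(|Z_{jw}(Ii)-Z_{jw}(I'i)|\le2^{-K'n}\big)\le(2|\cA|^2)^{-n},
\]
where $w\in\cA^{Kn}$ and $i\in\cA^\bN$ are random.
\end{definition}

\begin{proposition}\label{p.entropy}
If $\cA$ is separated, then $\Delta\ge\min\{1,h/\chi^\cc\}$.
\end{proposition}

We first put Theorem~\ref{t.hoch} in a form which is uniform in $j$.

\begin{lemma}\label{l.gain}
Assume $\Delta<1$. For each $\varepsilon\in(0,1)$ there is $\delta\in(0,1)$ such that for all large $l$
\[
H_{k,l}(\omega*\rho\nu_j)\ge\Delta l+\delta H_{k,l}(\omega)-3\delta\varepsilon l
\]
whenever $j\in J$, $2^{-\chi^\cc}\le2^k|\rho|\le1$, and $\omega$ is a finitely supported probability.
\end{lemma}

\begin{proof}
Split $\omega$ along $\cD_k$, use concavity, and rescale. It then suffices to prove
\[
H_l(\omega*\nu)\ge\Delta l+\delta H_l(\omega)-2\delta\varepsilon l
\]
for $\omega,\nu$ on $[0,1]$, where $\nu$ is an affine image of $\nu_j$ with ratio $\asymp1$. We always have $H_l(\omega*\nu)\ge H_l(\nu)-C\ge\Delta l-o(l)$. This settles the case $H_l(\omega)\le\varepsilon l$. In the remaining case we show that $H_l(\omega*\nu)\ge(\Delta+\delta)l$.

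Put $\varepsilon_1=(1-\Delta)\varepsilon/20$. By \eqref{e.super}, we can fix $p\ge1/\varepsilon_1$ with $H_{k,p}(\nu)\ge(\Delta-\varepsilon_1)p$ for all $k\ge0$ and all such $\nu$. Let $\delta_1$ be given by Theorem~\ref{t.hoch} for $\varepsilon_1$ and $p$. If $H_l(\omega*\nu)\ge H_l(\nu)+\delta_1l$, we are done for any $\delta<\delta_1$.

Otherwise we obtain sets $\cI,\cJ$. We use the identity $pH_l=\sum_{k=1}^lH_{k,p}+O(p^2)$. Applied to $\omega$, it gives $l-|\cJ|\ge(\varepsilon-4\varepsilon_1)l$, so $|\cI|\ge\varepsilon l/2$. Applied to $\nu$, it then gives
\[
H_l(\nu)\ge(\Delta-3\varepsilon_1)l+(1-\Delta)|\cI|-O(p)\ge\big(\Delta+(1-\Delta)\varepsilon/4\big)l.
\]
So any $\delta<\min\{\delta_1,(1-\Delta)\varepsilon/4\}$ works.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.entropy}]
Suppose that $\Delta<1$ and $\Delta\chi^\cc<h$. Put $K''=K'+\chi^\cc+1$ and fix $\varepsilon\in(0,1)$ with $4\varepsilon K''<h-\Delta\chi^\cc$. Take $\delta$ and a large $l$ from Lemma~\ref{l.gain}. We let $n\to\infty$. All estimates are uniform in $j\in J$.

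\emph{Step 1: local convolutions.} Divide $\cA^n$ into classes. Words $I$ in one class have the same last $L$ letters and the same sign of $\rho(j,I)$, and their values $\log|\rho(j,I)|$ lie in one interval of length $2^{-l}$. For fixed $L$ and $l$ there are $O(n)$ classes. Choose $L=L(l)$ large. By H\"older continuity, for $I,I_0$ in one class and every word $v$,
\begin{equation}\label{e.class}
\frac{\rho(j,Iv)}{\rho(j,I_0v)}=1+O(2^{-l}),\qquad \|Z_{jIv}-Z_{jI_0v}\|_\infty\le2^{-l}.
\end{equation}

Fix a class $\cC$ and $I_0\in\cC$, and let $I$ be uniform in $\cC$. Let $\nu^\cC$ be the law of $Z_j(Ii)$, and $\omega^{\cC,i}$ its law for fixed $i$. Let $k\ge k_0:=\lceil n\chi^\cc\rceil$. Write $i=vi'$, where $v$ is the shortest prefix with $|\rho(j,I_0v)|\le2^{-k}$. By \eqref{e.class},
\[
Z_j(Ivi')=t(j,Iv)+\rho(j,I_0v)Z_{jI_0v}(i')+O(2^{-k-l}),
\]
with a constant independent of $l$. Given $v$, the first two terms are independent, and the law of the first is a translate of $\omega^{\cC,i}$ up to the same error. Concavity and Lemma~\ref{l.gain} yield
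\begin{equation}\label{e.onescale}
H_{k,l}(\nu^\cC)\ge\Delta l+\delta\,\bE_iH_{k,l}(\omega^{\cC,i})-4\delta\varepsilon l.
\end{equation}

\emph{Step 2: summing over scales.} Let $k_1$ be the first number in $k_0+l,k_0+2l,\dots$ which exceeds $K'n$. Then $k_1\le K''n$. Let $\pi(j)$ be the probability of those $i$ for which the points $Z_j(Ii)$, $I\in\cA^n$, are more than $2^{-K'n}$ apart. For such $i$ we have $H_{k_1}(\omega^{\cC,i})=\log|\cC|$. Also $\bE_iH_{k_0}(\omega^{\cC,i})\le H_{k_0}(\nu^\cC)$ by concavity. Summing \eqref{e.onescale} over $k=k_0,k_0+l,\dots,k_1-l$, we get
\[
H_{k_1}(\nu^\cC)\ge(1-\delta)H_{k_0}(\nu^\cC)+\Delta(k_1-k_0)+\delta\pi(j)\log|\cC|-4\delta\varepsilon K''n.
\]
Average over $\cC$ with weights $|\cC|/|\cA|^n$. There are only $O(n)$ classes. So the average of $\log|\cC|$ is at least $nh-o(n)$, and that of $H_{k_0}(\nu^\cC)$ is at least $\Delta k_0-o(n)$. Therefore
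\begin{equation}\label{e.total}
H_{k_1}(\nu_j)\ge\Delta k_1+\delta n\big(\pi(j)h-\Delta\chi^\cc-4\varepsilon K''\big)-o(n).
\end{equation}

\emph{Step 3: a random past.} Put $k_2=\lceil\chi^\cc\rceil Kn$. The $k_2$-prefix $w$ of a random sequence has length between $Kn$ and $k_2$. Take a union bound over this length and over the pairs $I,I'$. Separation gives $\bE_w(1-\pi(jw))\le k_22^{-n}$. By \eqref{e.super} and \eqref{e.total},
\[
\underline H_{k_2+k_1}\ge\underline H_{k_2}+\Delta k_1+\delta n\big(h-\Delta\chi^\cc-4\varepsilon K''\big)-o(n).
\]
This contradicts $\underline H_k=\Delta k+o(k)$.
\end{proof}

\section{Dimension of unstable slices}\label{s.slices}

\subsection{From projections to slices}

\begin{proposition}\label{p.slice}
If $\cA$ is separated, then for every $j\in J$ the part of $\Phi$ over $\{j\}\times U$ has Hausdorff dimension at least $d(\cA)$.
\end{proposition}

\begin{proof}
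For $q\in(1,2]$ let $H^q(X)=(1-q)^{-1}\log\sum_x\bP(X=x)^q$ be the R\'enyi entropy, and let $H_k^q$ be its value for the partition $\cD_k$. If $Y$ takes at most $C$ values given $X$, then $H^q(X)\le H^q(X,Y)\le H^q(X)+\log C$.

Let $w$ be the $k$-prefix of $i$. Let $X$ be the $\cD_k$-cell of $t(j,w)$, and $Y$ the $\cD_{k+l}$-cell of $Z_j(i)$. By Jensen's inequality,
\[
\sum_{x,y}\bP(X=x,Y=y)^q\le\sum_x\bP(X=x)^q\cdot\max_w\sum_y\bP(Y=y\mid w)^q.
\]
Since $Z_j(i)=t(j,w)+O(2^{-k})$, it follows that
\[
H^q_{k+l}(\nu_j)\ge H^q_k(\nu_j)+\inf_{j'}H^q_l(\nu_{j'})-C,
\]
with $C$ independent of $q$. For fixed $l$ only finitely many cells are involved, so $H_l^q(\nu_{j'})\to H_l(\nu_{j'})$ as $q\to1$, uniformly in $j'$. Given $\Delta'<\Delta$, choose $l$ large and then $q$ close to $1$. Iterating the last inequality, we obtain
\begin{equation}\label{e.Lq}
H^q_k(\nu_j)\ge\Delta'k-C\qquad\text{for all }j,k.
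\end{equation}

Let $\hat\nu$ be the law of the graph point over $(j,i)$, and put $r_n=c2^{-n\chi^\u}$ with $c$ small. By \eqref{e.gap}, a ball of radius $r_n$ centered in the support of $\hat\nu$ meets only one cylinder $I\in\cA^n$. In the ball $Z_j$ varies by $O(r_n)$, so $Z_{jI}$ varies by $O(2^{-n(\chi^\u-\chi^\cc)})$. By \eqref{e.Lq},
\[
\int\hat\nu(B(X,r_n))^{q-1}\,d\hat\nu(X)\le C\,2^{-n(q-1)(h+\Delta'(\chi^\u-\chi^\cc))}.
\]
By Markov's inequality and the Borel--Cantelli lemma, the lower local dimension of $\hat\nu$ is almost everywhere at least $(h+\Delta'(\chi^\u-\chi^\cc))/\chi^\u$. Let $\Delta'\to\Delta$ and apply Proposition~\ref{p.entropy}.
\end{proof}

The projection from the graph over $\cR$ to $J$ is Lipschitz, and $\dimH J=d^\s$. So the slicing inequality of Section~\ref{s.prelim} gives the following.

\begin{corollary}\label{c.lower}
If there are separated families with $d(\cA)$ arbitrarily close to $d$, then $\dimH\Phi\ge d^\s+d$.
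\end{corollary}

\subsection{Separation by the past}

Let $\xi,\xi'\in\Xi$ lie on one local stable manifold. We call this pair \emph{transverse} if there is $c>0$ such that
\[
|D(\zeta,\eta)|+|D(\zeta',\eta')|\ge c\dist(\zeta,\eta)
\]
whenever $\zeta,\eta$ lie near $\xi$ on one local unstable manifold, and $\zeta',\eta'$ are their images under stable holonomy on a local unstable manifold near $\xi'$.

\begin{proposition}\label{p.trans}
If there is a transverse pair, then $\dimH\Phi\ge d^\s+d$.
\end{proposition}

\begin{proof}
Transversality is an open condition, and by \eqref{e.D} it is preserved by $\tau$. So we may assume first that $\xi$ has a dense forward orbit, and then that $\xi,\xi'$ lie in the interior of $\cR$. We obtain open sets $J_1,J_2,U_1$ such that
\[
|Z_{j}(u)-Z_{j}(u')|+|Z_{j'}(u)-Z_{j'}(u')|\ge c\dist(u,u')
\]
for $j\in J_1$, $j'\in J_2$, and $u,u'\in U_1$. For fixed $u,u'$, one of the two terms is therefore at least half the right side for all $j\in J_1$, respectively all $j'\in J_2$.

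Take $\cA$ from Lemma~\ref{l.horse}. Fix distinct $I,I'\in\cA^n$, a sequence $i$, and a word $v$. Apply the above to $u=vIi$ and $u'=vI'i$. By \eqref{e.ifs} and \eqref{e.gap}, there is a letter $a$ such that
\[
|Z_{jav}(Ii)-Z_{jav}(I'i)|\ge c2^{-(n+|v|)\chi^\u}\qquad\text{for all }j\in J.
\]
Let $K'>(K+1)\chi^\u$, and reveal $w\in\cA^{Kn}$ starting from its last letter. At each step, some letter excludes the event in Definition~\ref{d.sep}. So this event has probability at most $(1-1/|\cA|)^{Kn}$. For large $K$ this shows that $\cA$ is separated, and Corollary~\ref{c.lower} applies.
\end{proof}

\section{Critical regularity of the stable slope}\label{s.slope}

In this section $T$ is $C^\infty$.

\subsection{The holonomy modulo polynomials}

Along $\phi_\xi$ choose a normal vector field $n_\xi(u)$ such that, modulo the tangent to the unstable leaf, $n_\xi(0)$ is the chosen unit vector of $F^\s_\xi$ and
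\[
d\tau\,n_\xi(u)=\mu(\xi)\,n_{\tau\xi}(\kappa(\xi)u).
\]
It is obtained from the unit normal by multiplication with a convergent product along the backward orbit. Like $L_\xi$, it is smooth with uniform bounds and H\"older in $\xi$. By the product formula for the derivative of the unstable holonomy, $n_\xi$ is invariant under that derivative.

Extend $(u,z)$ to a chart $(s,u,z)$ of $M\times\bR$: the point $(s,u,z)$ lies over $\exp(s\,n_\xi(u))$ and has the same height $x$ as $(0,u,z)$. In these charts
\[
\partial_sT(0,u,z)=(\mu(\xi),\,*\,,\mathsf b_\xi(u,z)),
\]
where $\mathsf b_\xi$ is smooth. The stable direction of $T$ at $Y=(u,z)\in\Gamma_\xi$ is spanned by a vector $(1,\mathsf a_\xi(u),\sigma_\xi(Y))$. Its invariance and \eqref{e.diag} give
\begin{equation}\label{e.sigma}
\mu(\xi)\,\sigma_{\tau\xi}\circ T=\lambda(\xi)\sigma_\xi+\mathsf b_\xi .
\end{equation}

Let $\cP$ be the space of polynomials in $(u,z)$ of degree at most $m$, where $m$ is large. Subtract from $\mathsf b_\xi/\mu(\xi)$ its Taylor polynomial of degree $m$ at the origin, and call the result $\hat{\mathsf b}_\xi$. If $\min|\lambda|^{m+1}>\max(|\lambda|/\mu)$, then the series
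\[
S_\xi=\sum_{k\ge1}\frac{\lambda_{k-1}}{\mu_{k-1}}(\tau^{-k+1}\xi)\;\hat{\mathsf b}_{\tau^{-k}\xi}\circ T^{-k}
\]
converges exponentially fast in every $C^k(\cW_\xi)$, and is H\"older in $\xi$. It satisfies $S_{\tau\xi}\circ T=(\lambda/\mu)(\xi)S_\xi+\hat{\mathsf b}_\xi$. Define $V_\xi=\sigma_\xi-S_\xi$ on $\Gamma_\xi$. By \eqref{e.sigma},
\begin{equation}\label{e.V}
V_{\tau\xi}\circ T-\frac{\lambda(\xi)}{\mu(\xi)}V_\xi\in\cP\qquad\text{on }T^{-1}\Gamma_{\tau\xi}.
\end{equation}

Let $\xi'\in\Xi$ lie on the local stable manifold of $\xi$, with small $s$-coordinate $\delta$. Let $\Pi_{\xi,\xi'}$ be the stable holonomy of $T$ from $\Gamma_\xi$ to the unstable leaf over $\xi'$.

\begin{lemma}\label{l.expand}
If $m$ is large enough, then for all such $\xi,\xi'$ there is $Q\in\cP$ with
\[
L_{\xi'}\circ\Pi_{\xi,\xi'}=Q+\delta V_\xi+O(|\delta|^{1+\theta})\qquad\text{uniformly on }\Gamma_\xi.
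\]
The lower bound required of $m$ is locally uniform in $T$.
\end{lemma}

\begin{proof}
In the chart at $\xi$, the unstable leaf over $\xi'$ is a graph $s=g(u)$. Here $g(u)=\delta+O(|\delta|^{1+\theta})$, by the invariance of $n_\xi$ and the regularity of the unstable holonomy. Stable manifolds are uniformly $C^2$, so
\[
\Pi_{\xi,\xi'}(Y)=Y+\delta\,(1,\mathsf a_\xi,\sigma_\xi)+O(|\delta|^{1+\theta}).
\]
Put $L'(u,z)=L_{\xi'}(g(u),u,z)$. This function is smooth with uniform bounds, and $\|L'-z\|_{C^2}=O(|\delta|^\theta)$ by Lemma~\ref{l.L}. Hence, for some $\theta_0>0$ independent of $m$,
\begin{equation}\label{e.first}
L_{\xi'}\circ\Pi_{\xi,\xi'}=L'+\delta\sigma_\xi+O(|\delta|^{1+\theta_0})=(L'+\delta S_\xi)+\delta V_\xi+O(|\delta|^{1+\theta_0}).
\end{equation}

To replace the smooth term by a polynomial, we apply \eqref{e.first} at an earlier time. Let $n=\lfloor c\log(1/|\delta|)\rfloor$, $\bar\xi=\tau^{-n}\xi$, and $\bar\xi'=\tau^{-n}\xi'$, with displacement $\bar\delta$. Choose $c>0$, independent of $m$, so small that
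\[
|\bar\delta|\le|\delta|^{1/2},\qquad|\lambda_n(\bar\xi')|\le|\delta|^{-1},\qquad|\lambda_n(\bar\xi')||\bar\delta|^{1+\theta_0}\le|\delta|^{1+\theta_0/2}.
\]
By bounded distortion along the stable arc, $\lambda_n(\bar\xi')\bar\delta=\delta(1+O(|\delta|^{1/2}))\lambda_n(\bar\xi)/\mu_n(\bar\xi)$. Moreover,
\[
L_{\xi'}\circ\Pi_{\xi,\xi'}=\lambda_n(\bar\xi')\;L_{\bar\xi'}\circ\Pi_{\bar\xi,\bar\xi'}\circ T^{-n}.
\]
Insert \eqref{e.first} for $\bar\xi,\bar\xi'$ into the right side. Its error term contributes $O(|\delta|^{1+\theta_0/2})$. By \eqref{e.V}, its $V$-term contributes $\delta V_\xi+O(|\delta|^{3/2})$ modulo $\cP$. Finally, $T^{-n}\cW_\xi$ has diameter $O(|\delta|^{c'})$, with $c'>0$ independent of $m$. Replacing the smooth term by its Taylor polynomial therefore costs $O(|\delta|^{c'(m+1)-1})$, which is $O(\delta^2)$ for large $m$. The linear map $T^{-n}$ preserves $\cP$, and the lemma follows.
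\end{proof}

\subsection{Separation by the future}

We call $T$ \emph{nondegenerate} if, for some $m$ as in Lemma~\ref{l.expand} and some $\xi\in\Xi$, the function $V_\xi$ and the monomials of degree at most $m$ are linearly independent on $\Gamma_\xi$.

\begin{proposition}\label{p.nondeg}
If $T$ is nondegenerate, then $\dimH\Phi\ge d^\s+d$.
\end{proposition}

\begin{proof}
The independence is witnessed by a nonzero determinant at $p=\dim\cP+1$ points. By \eqref{e.V} it passes from $\tau\xi$ to $\xi$, with witnesses closer to the center. It also persists when $\xi$ and the witnesses are moved slightly. So we may assume first that $\xi$ has a dense backward orbit, and then that $\xi=(j_*,u_*)$ and the base points of the witnesses lie in the interior of $\cR$. Use this $u_*$ to define $Z_j$.

By continuity there are $c_0>0$, a neighborhood $J_1=J_2$ of $j_*$, and neighborhoods $U_1,\dots,U_p$ of the witnesses with the following property. For $j\in J_1$ and any graph points $Y_l$ over $\{j\}\times U_l$, we have $\max_l|(Q+V_{(j,u_*)})(Y_l)|\ge c_0$ for all $Q\in\cP$. Consequently, for each $j\in J_1$ and $Q\in\cP$ there is $l$ with
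\begin{equation}\label{e.witness}
|Q+V_{(j,u_*)}|\ge c_0\qquad\text{over all of }\{j\}\times U_l.
\end{equation}

Take $\cA$ from Lemma~\ref{l.horse}. Fix $j\in J_1$, distinct $I,I'\in\cA^n$, and a word $v$. Put $\xi=(jIv,u_*)$ and $\xi'=(jI'v,u_*)$. By \eqref{e.gap}, their displacement satisfies $c^{n+|v|}\le|\delta|\le C2^{-c|v|}$. Let $Y\in\Gamma_\xi$ be the point over $(jIv,i')$. Then $Z_{jIv}(i')$ is the $z$-coordinate of $Y$, and $Z_{jI'v}(i')=L_{\xi'}(\Pi_{\xi,\xi'}Y)$. By \eqref{e.ifs} and Lemma~\ref{l.expand},
\[
Z_j(Ivi')-Z_j(I'vi')=-\rho(j,I'v)\,\delta\,\big((Q+V_\xi)(Y)+O(|\delta|^\theta)\big)
\]
for some $Q\in\cP$ independent of $i'$. If $|v|$ exceeds a constant $k_0$, the error term is less than $c_0/2$. By \eqref{e.witness} there is then a letter $a$ such that
\[
|Z_j(Ivi')-Z_j(I'vi')|\ge c^{\,n+|v|}\qquad\text{for all }i'\text{ beginning with }a.
\]
Given $B\in\bN$, choose $K'$ with $2^{-K'}<c^{B+1}$, and reveal the first $Bn$ letters of $i$ in order. We get
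\[
\bP\big(|Z_j(Ii)-Z_j(I'i)|\le2^{-K'n}\big)\le(1-1/|\cA|)^{Bn-k_0-1}.
\]
Since $Jw\subset J_1$ for every nonempty word $w$, a large $B$ shows that $\cA$ is separated with $K=1$. Now apply Corollary~\ref{c.lower}.
\end{proof}

\begin{proposition}\label{p.generic}
In the space of Theorem~\ref{tC}, the nondegenerate maps contain an open and dense set.
\end{proposition}

\begin{proof}
Work in a small open set of maps on which one value of $m$ can be used. The graph, its stable bundle, the charts, and the series $S_\xi$ depend continuously on $T$. So a nonzero determinant at finitely many witnesses persists.

For density, let $\xi$ be periodic and let $W^-$ be the union of the backward images of $\phi_\xi([-r,r])$. It is a finite union of compact arcs. The chart at $\xi$ and the function $S_\xi$ depend only on the restriction of $T$ over an arbitrarily small neighborhood of $W^-$. Let $p=\dim\cP+1$. In the base of $\Gamma_\xi$ choose $p+m$ points $\eta_l$ which are homoclinic to the orbit of $\xi$ and lie on distinct nonperiodic orbits. Choose forward iterates $\zeta_l$ of $\eta_l$ outside $W^-$. Each $\zeta_l$ is isolated from $W^-$ and from all other points of these orbits.

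Replace $T_\zeta(x)$ by $T_\zeta(x)+\psi(\zeta)$, with $\psi$ small and supported near the $\zeta_l$. The value $\psi(\zeta_l)$ moves the height $\Phi(\eta_l)$. The derivative of $\psi$ at $\zeta_l$ along $F^\s$ then moves $\sigma_\xi$ at that point. Neither affects the other $\eta_{l'}$. Thus the pairs $(z_l,V_l)$ at these points can be chosen independently in small open subsets of $\bR^2$, while the coordinates $u_l$ stay fixed and distinct.

A nonzero expression $Q(u,z)+cV$ with $Q\in\cP$ vanishes identically in $(z,V)$ for at most $m$ values of $u$. So we can select points and their pairs $(z_l,V_l)$ one at a time, each time lowering the dimension of the space of such expressions which vanish at all selected points. After $p$ steps this space is trivial, and the perturbed map is nondegenerate.
\end{proof}

\subsection{The polynomial case over an Anosov map}

\begin{proposition}\label{p.deg}
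Let $\tau$ be Anosov. If $\Phi$ is not Lipschitz and $T$ is not nondegenerate, then there is a transverse pair.
\end{proposition}

\begin{proof}
By Lemma~\ref{l.osc} and compactness, for polynomials of any fixed degree we have
\begin{equation}\label{e.norming}
\sup_{\cW_\xi}|Q|\le C\sup_{\Gamma_\xi}|Q|,\qquad\text{uniformly in }\xi.
\end{equation}

\emph{Step 1: extending the stable bundle.} Fix $m$ as in Lemma~\ref{l.expand}. By assumption and \eqref{e.norming}, $V_\xi$ is the restriction of a unique $P_\xi\in\cP$. Locally in $\xi$, this polynomial is found by interpolation at finitely many points of $\Gamma_\xi$, so it is H\"older in $\xi$. Put $\tilde\sigma_\xi=S_\xi+P_\xi$. This is a smooth extension of $\sigma_\xi$ to $\cW_\xi$, with uniform bounds and H\"older dependence on $\xi$ in each $C^k$ norm.

If $\tilde\sigma$ is substituted in \eqref{e.sigma}, the difference of the two sides is a polynomial. It vanishes on $T^{-1}\Gamma_{\tau\xi}$, so it is zero. Hence the line fields $e_\xi=(1,\mathsf a_\xi,\tilde\sigma_\xi)$ on the windows $\cW_\xi$ are $dT$-invariant. They project to $F^\s$, and along the graph they agree with the stable bundle of $T$.

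\emph{Step 2: extending the holonomy.} Let $(\xi_t)$ be the local stable manifold of $\xi$, parametrized by the $s$-coordinate. The windows $\cW_{\xi_t}$ fill a three-dimensional neighborhood. On it use the coordinates $(t,u,z)$, where $t$ labels the window and $u,z$ come from the chart at $\xi$.

The base leaves are graphs $s=g_t(u)$ solving an equation $g'=f(g,u)$, with $f\in C^{1+\theta}$ and $f(0,u)=0$. The invariance of $n_\xi$ means that $\partial_sf(0,u)=0$. So $g_t'$ and $\partial_tg_t-1$ are $O(|t|^\theta)$ in $C^1$. Also $F^\s$ is $C^{1+\theta}$. It follows that the line fields $e_{\xi_t}$ are spanned by $(1,X_t(u,z))$, where $X_t$ depends continuously on $t$ in $C^1$ and
\[
X_0=(\mathsf a_\xi,\tilde\sigma_\xi)\in C^{1+\theta},\qquad\|X_t-X_0\|_{C^1}=O(|t|^\theta).
\]

For $\xi'=\xi_\delta$ with $\delta$ small, the flow of this field is a $C^1$ map from $\frac12\cW_\xi$ into $\cW_{\xi'}$. By uniqueness of integral curves it extends $\Pi_{\xi,\xi'}$, and we denote it by the same symbol. These maps depend continuously on the two points of the stable arc in $C^1$, compose along the arc, and commute with $T$. In the coordinates above, $\Pi_{\xi,\xi'}={\rm id}+\delta X_0+O(|\delta|^{1+\theta})$ in $C^1$. Since $\|L'-z\|_{C^2}=O(|\delta|^\theta)$, we get
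\[
L_{\xi'}\circ\Pi_{\xi,\xi'}=L'+\delta\tilde\sigma_\xi+O(|\delta|^{1+\theta})\qquad\text{in }C^1(\tfrac12\cW_\xi).
\]
The function $L'+\delta\tilde\sigma_\xi$ is smooth with uniform bounds. Repeat the passage to time $-n$ from the proof of Lemma~\ref{l.expand}, now in the $C^1$ norm, which composition with the linear contraction $T^{-n}$ does not increase. We obtain polynomials $Q_{\xi,\xi'}$ of a fixed degree, possibly larger than $m$, with
\begin{equation}\label{e.C1}
L_{\xi'}\circ\Pi_{\xi,\xi'}=Q_{\xi,\xi'}+O(|\delta|^{1+\theta})\qquad\text{in }C^1(\tfrac12\cW_\xi).
\end{equation}

\emph{Step 3: the alternative.} Suppose that $\partial_u(L_{\xi'}\circ\Pi_{\xi,\xi'})(Y)\ne0$ for some $\xi,\xi'$ and $Y\in\Gamma_\xi$. Then $(L_\xi,L_{\xi'}\circ\Pi_{\xi,\xi'})$ is a local diffeomorphism at $Y$. By $C^1$ continuity, these maps are uniformly bi-Lipschitz near $Y$ when $\xi,\xi'$ are moved slightly along their stable manifold. By Lemma~\ref{l.L}(c), the base points of $Y$ and $\Pi_{\xi,\xi'}(Y)$ form a transverse pair.

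Suppose instead that this derivative always vanishes on $\Gamma_\xi$. By \eqref{e.C1} and \eqref{e.norming}, $\partial_uQ_{\xi,\xi'}=O(|\delta|^{1+\theta})$ on the whole window. Hence, on $\frac12\cW_\xi$, the derivative of $\Pi_{\xi,\xi'}$ maps $\ker dL_\xi$ to a line making an angle $O(|\delta|^{1+\theta})$ with $\ker dL_{\xi'}$. Divide a fixed short stable arc into $k$ equal parts. The derivatives of all partial holonomies and of their inverses are bounded. So, on $\frac14\cW_\xi$, the angle for the whole arc is $O(k\cdot k^{-1-\theta})$, and therefore zero.

Thus $L_{\xi'}\circ\Pi_{\xi,\xi'}$ depends only on $z$ in $\frac14\cW_\xi$. It vanishes at the origin, hence on $\{z=0\}$. This is the hypothesis of Lemma~\ref{l.torus}, so $\Phi$ is Lipschitz, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{s.proofs}

\begin{proof}[Proof of Theorem~\ref{tD}]
It suffices to consider the graph over one rectangle $\cR=J\times U$. For small $r$, cover $J$ by $r^{-d^\s+o(1)}$ sets $J'$ of diameter $r$. Recall that $\Phi$ is Lipschitz along stable fibers.

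Partition $U$ into cylinders with $|\lambda_v|^{-1}\asymp r$. By the Gibbs property there are $\asymp r^{-d_1}$ of them. By \eqref{e.osc}, the graph over each $J'\times U_v$ has diameter $O(r)$. So $\overline\dim_{\rm B}\Phi\le d^\s+d_1$.

Now partition $U$ into cylinders with $\kappa_v^{-1}\asymp r$. The Gibbs property gives $\sum_v|\lambda_v|^{-1}\kappa_v^{1-d_2}\asymp1$, that is,
\[
\sum_v|\lambda_v|^{-1}/r\asymp r^{-d_2}.
\]
By \eqref{e.osc}, the graph over $J'\times U_v$ is covered by $C|\lambda_v|^{-1}/r$ balls of radius $r$. So $\overline\dim_{\rm B}\Phi\le d^\s+d_2$.

Under the additional hypotheses, the $U_v$ are nonoverlapping intervals of length $\asymp r$. By Lemma~\ref{l.osc}, the graph over $\{j\}\times U_v$ is a curve of height at least $c|\lambda_v|^{-1}$, for every $j$. Let $j$ range over a maximal $r$-separated subset of $J$. A ball of radius $r$ meets boundedly many of these curves. So at least $r^{-d^\s-d_2+o(1)}$ balls are needed, and $d_2=d$.
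\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
A Lipschitz graph over $M$ has dimension two. Assume that $\Phi$ is not Lipschitz, and note that $d^\s=1$. If $T$ is nondegenerate, Proposition~\ref{p.nondeg} gives $\dimH\Phi\ge1+d$. Otherwise Propositions~\ref{p.deg} and~\ref{p.trans} give the same bound. Theorem~\ref{tD} gives $\overline\dim_{\rm B}\Phi\le1+d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
Here $d^\s=1$ and $d=2-\gamma$. Item (ii) follows from Proposition~\ref{p.example} and Theorem~\ref{tD}.

For (i), the definition of $D$ gives
\[
D(\xi,\eta)=\sum_{n\in\bZ}\lambda^{-n-1}\big(p(A^n\eta)-p(A^n\xi)\big).
\]
Let $e^\s,e^\u$ be unit eigenvectors and let $\xi'=\xi+\delta e^\s$. The termwise derivative of $D(\xi',\xi'+ue^\u)-D(\xi,\xi+ue^\u)$ with respect to $u$ is $G(\xi+ue^\u,\delta)$, where
\[
G(\xi,\delta)=\sum_{n\in\bZ}\lambda^{-n-1}\kappa^n\big(\partial_up(A^n(\xi+\delta e^\s))-\partial_up(A^n\xi)\big).
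\]
The terms are $O((\kappa^{1-\alpha}/\lambda)^n)$ for $n\ge0$, and $O((\lambda/\kappa)^{|n|})$ for $n<0$. Since $\alpha>1-\gamma$, the series converges uniformly and $G$ is continuous. If $G(\xi,\delta)\ne0$ for some $\xi$ and some small $\delta$, then $\xi,\xi'$ is a transverse pair. Proposition~\ref{p.trans} and Theorem~\ref{tD} then give the formula. Otherwise $D$ is invariant under local stable holonomy, and $\Phi$ is Lipschitz by Lemma~\ref{l.torus}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
Combine Propositions~\ref{p.generic} and~\ref{p.nondeg} with the upper bound of Theorem~\ref{tD}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBR} K.~Bara\'nski, B.~B\'ar\'any, and J.~Romanowska, \emph{On the dimension of the graph of the classical Weierstrass function}, Adv. Math. \textbf{265} (2014).
\bibitem{BHR} B.~B\'ar\'any, M.~Hochman, and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures}, Invent. Math. \textbf{216} (2019).
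\bibitem{Bed} T.~Bedford, \emph{The box dimension of self-affine graphs and repellers}, Nonlinearity \textbf{2} (1989).
\bibitem{Bow} R.~Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
\bibitem{DGGJ} L.~J.~D\'iaz, K.~Gelfert, M.~Gr\"oger, and T.~J\"ager, \emph{Hyperbolic graphs: critical regularity and box dimension}, arXiv:1702.06416.
\bibitem{EPZ} A.~Eskin, R.~Potrie, and Z.~Zhang, \emph{Geometric properties of partially hyperbolic measures and applications to measure rigidity}, preprint, 2023.
\bibitem{Fed} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fra} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14}, 1970.
\bibitem{HNW} D.~Hadjiloucas, M.~Nicol, and C.~Walkden, \emph{Regularity of invariant graphs over hyperbolic systems}, Ergodic Theory Dynam. Systems \textbf{22} (2002).
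\bibitem{Has} B.~Hasselblatt, \emph{Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems \textbf{14} (1994).
\bibitem{Hoc} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).
\bibitem{HR} M.~Hochman and A.~Rapaport, \emph{Hausdorff dimension of planar self-affine sets and measures with overlaps}, J. Eur. Math. Soc. \textbf{24} (2022).
\bibitem{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012).
\bibitem{KMY} J.~L.~Kaplan, J.~Mallet-Paret, and J.~A.~Yorke, \emph{The Lyapunov dimension of a nowhere differentiable attracting torus}, Ergodic Theory Dynam. Systems \textbf{4} (1984).
\bibitem{LPTX} J.~Li, W.~Pan, Y.~Tong, and D.~Xu, \emph{Dimensions of surface repellers and attractors of non-linear planar IFSs}, arXiv:2608.30744.
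\bibitem{Liu} P.~Liu, \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, arXiv:2612.15169.
\bibitem{MM} H.~McCluskey and A.~Manning, \emph{Hausdorff dimension for horseshoes}, Ergodic Theory Dynam. Systems \textbf{3} (1983).
\bibitem{McM} C.~McMullen, \emph{The Hausdorff dimension of general Sierpi\'nski carpets}, Nagoya Math. J. \textbf{96} (1984).
\bibitem{New} S.~Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. \textbf{92} (1970).
\bibitem{PV} J.~Palis and M.~Viana, \emph{On the continuity of Hausdorff dimension and limit capacity for horseshoes}, Lecture Notes in Math. 1331, Springer, 1988.
\bibitem{PS} Y.~Peres and B.~Solomyak, \emph{Existence of $L^q$ dimensions and entropy dimension for self-conformal measures}, Indiana Univ. Math. J. \textbf{49} (2000).
\bibitem{PR} A.~A.~Pinto and D.~A.~Rand, \emph{Smoothness of holonomies for codimension 1 hyperbolic dynamics}, Bull. London Math. Soc. \textbf{34} (2002).
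\bibitem{PU} F.~Przytycki and M.~Urba\'nski, \emph{On the Hausdorff dimension of some fractal sets}, Studia Math. \textbf{93} (1989).
\bibitem{Rap} A.~Rapaport, \emph{Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\bR$}, preprint, 2024.
\bibitem{RS} H.~Ren and W.~Shen, \emph{A dichotomy for the Weierstrass-type functions}, Invent. Math. \textbf{226} (2021).
\bibitem{She} W.~Shen, \emph{Hausdorff dimension of the graphs of the classical Weierstrass functions}, Math. Z. \textbf{289} (2018).
\bibitem{TZ} M.~Tsujii and Z.~Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. \textbf{197} (2023).
\bibitem{Wu} M.~Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.
\end{thebibliography}

\end{document}
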